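\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Random walks in cones with general stable limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random walks that are attracted to a general stable law and killed outside a cone. We find the tail of the exit time, prove a conditional invariance principle and a local limit theorem, and show that the positive harmonic function is unique. The limit may have any index $\alpha\in(0,2]$ and a non-symmetric or singular L\'evy measure, and no rate of convergence is required. We assume an almost necessary bound on the jumps into the cone, which is automatic when the L\'evy measure charges the cone. The Harnack inequality may fail in this setting, and we replace it by a boundary Harnack principle for monotone functions.
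\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with random walks killed upon leaving a cone $\cC\subset\R^d$, $d\ge2$. Let $X,X_1,X_2,\dots$ be i.i.d.\ random vectors, let $S_n=X_1+\dots+X_n$, and set
\[
\tau_x=\inf\{n\ge1: x+S_n\notin\cC\},\qquad x\in\cC .
\]
We want to describe the tail of $\tau_x$, the walk conditioned on $\tau_x>n$, and the harmonic functions of the killed walk. The latter are the Borel functions $h:\cC\to[0,\infty)$ with
\begin{equation}\label{eq:harm}
h(x)=\EE[h(x+X);\,x+X\in\cC]\qquad\forall x\in\cC .
\end{equation}
We fix a unit vector $e$, write $x'$ for the projection of $x$ onto $e^\perp$, and consider cones of the form
\begin{equation}\label{eq:cone}
\cC=\{\delta>0\},\qquad \delta(x)=x\cdot e-\phi(x'),
\end{equation}
where $\phi$ is positively homogeneous of degree one and $L$-Lipschitz for some $L\ge1$. This includes all nonempty open convex cones other than $\R^d$, and the complements of their closures.

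\subsection{Background}

On the half-line the problem is classical. By means of the Wiener--Hopf factorization it has been solved for walks attracted to stable laws of any index; see \cite{Spi64,Rog71,Don85,VW09}.

For cones there is no such factorization. The basic results are due to Denisov and Wachtel \cite{DW15}, and concern centered walks with identity covariance. Let $p$ be the degree of the positive homogeneous solution of $\Delta u=0$ in $\cC$ that vanishes on $\partial\cC$. Under moment conditions, the following is known:
\begin{itemize}
\item[(1)] There is a harmonic function $V$ such that $\PP(\tau_x>n)\sim V(x)n^{-p/2}$.
\item[(2)] The conditioned walk has a scaling limit \cite{DW15,DuW20}.
\item[(3)] On the lattice, $\PP(x+S_n=y,\ \tau_x>n)$ is of order $n^{-p-d/2}$.
\item[(4)] On the lattice, $V$ is the only positive harmonic function, up to a constant.
\end{itemize}
The hypotheses for (1) were refined in \cite{DW19,DW24}. One needs $\EE|X|^p<\infty$ if $p>2$, and $\EE|X|^2\log(1+|X|)<\infty$ if $p\le2$. Property (4) was proved for bounded steps in \cite{Ras14,BMS15,MS19}. For convex cones it was proved in \cite{DRTW22}, under a moment condition whose order grows with the dimension.

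Much less is known for heavy tails. Cygan, Denisov, Palmowski and Wachtel \cite{CDPW24} obtained analogs of (1) and (2) for circular cones and for a class of walks in the normal domain of attraction of a rotationally invariant stable law with $\alpha\ne1$. They rely on fine properties of the limit process in the cone \cite{BB04,BPW18}. Such properties have been extended to stable processes whose spectral density is bounded above and below \cite{Lez24}. To our knowledge, the extension of (1)--(4) to general domains of attraction has remained open. The following are typical examples outside the scope of these works:
\begin{itemize}
\item centered walks attracted to a Gaussian law, with $\EE|X|^2\log(1+|X|)=\infty$;
\item isotropic walks with $\PP(|X|>t)\sim t^{-\alpha}\log t$, where $\alpha<2$;
\item walks with i.i.d.\ symmetric heavy-tailed coordinates, in a cone around a coordinate axis.
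\end{itemize}
In the last example, the L\'evy measure of the limit is carried by the axes.

Our standing assumption is that, for some sequence $a_n>0$,
\begin{equation}\label{eq:A}\tag{A}
S_n/a_n\ \text{ converges in law to a distribution with support }\R^d .
\end{equation}
The limit is then the law of $Z_1$, where $Z$ is a strictly stable L\'evy process of some index $\alpha\in(0,2]$. We denote its L\'evy measure by $\nu$. The support condition excludes only laws carried by a hyperplane and, for $\alpha<1$, laws carried by a half-space; see \cite{PV88}.

\subsection{Main results}

Let $\sigma_y=\inf\{s\ge0:y+Z_s\notin\cC\}$. We define the exponent of the cone by
\begin{equation}\label{eq:p}
p=-\alpha\,\limsup_{t\to\infty}\frac{\log\PP(\sigma_e>t)}{\log t}.
\end{equation}
For standard Brownian motion this is the exponent introduced above. We will assume:
\begin{equation}\label{eq:M}\tag{M}
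\text{either }\ p<\alpha,\quad\text{or }\ \EE\big[|X|^q;\,\dist(X,\cC)\le\eps|X|\big]<\infty\ \text{ for some } q>p,\ \eps>0 .
\end{equation}

The cone $\Gamma=\{x\cdot e>L|x'|\}$ satisfies $\cC+\overline\Gamma\subset\cC$. We write $x\preceq y$ if $y-x\in\overline\Gamma$, and call a function \emph{monotone} if it is nondecreasing for this order.

Our first result extends (1) and (2). It needs no lattice or smoothness assumption on the law of $X$.

\begin{theorem}[Exit time and conditional limit]\label{thm:main}
Assume \eqref{eq:A} and \eqref{eq:M}. Then there are a slowly varying function $\ell$ and a monotone harmonic function $V$, with $V(x)>0$ whenever $\delta(x)$ is large enough, such that:
\begin{itemize}
\item[(i)] For every $x\in\cC$,
\[
\PP(\tau_x>n)=\big(V(x)+o(1)\big)\,n^{-p/\alpha}\ell(n)\qquad\text{as }n\to\infty .
\]
\item[(ii)] If $V(x)>0$, then the law of $\big((x+S_{\lfloor nt\rfloor})/a_n\big)_{t\in[0,1]}$ conditioned on $\tau_x>n$ converges weakly in the Skorokhod space. The limit depends only on $Z$ and $\cC$.
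\end{itemize}
\end{theorem}

Next we turn to uniqueness. For walks on $\Z^d$ we set $\cD=\cC\cap\Z^d$ and use the following irreducibility condition: there is a finite set $\cD_0\subset\cD$ such that, for every $R>0$,
\begin{equation}\label{eq:I}\tag{I}
\inf\big\{\PP(x+S_n=y\text{ for some }n<\tau_x):\ x,y\in\cD\setminus\cD_0,\ |x-y|\le R\big\}>0 .
\end{equation}
This holds in the orthant if all unit steps have positive probability. It also holds for every irreducible walk on $\Z^d$ if $\partial\cC\setminus\{0\}$ is $C^1$, and so in every planar cone. Indeed, far from the vertex the boundary is then nearly flat, and the walk can leave or approach it by repeating a single step.

\begin{theorem}[Classification of harmonic functions]\label{thm:unique}
Assume \eqref{eq:A} and \eqref{eq:M}.
\begin{itemize}
\item[(i)] Every monotone harmonic function on $\cC$ is a multiple of $V$.
\item[(ii)] If $X\in\Z^d$ and \eqref{eq:I} holds, then every $h:\cD\to[0,\infty)$ that satisfies \eqref{eq:harm} on $\cD$ is a multiple of $V$.
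\end{itemize}
\end{theorem}

For walks with finite variance, part (ii) lowers the moment condition of \cite{DRTW22} to $\EE|X|^{p+\eps}<\infty$ if $p\ge2$, and removes it if $p<2$.

Our third result extends (3). Objects associated with the reversed walk $-S_n$ in $\cC$ carry a hat.

\begin{theorem}[Local limit theorem]\label{thm:local}
Assume \eqref{eq:A}, and that both $X$ and $-X$ satisfy \eqref{eq:M}. Let $X\in\Z^d$, and assume that the differences of points of its support generate the group $\Z^d$. Then there is $\varkappa>0$, depending only on $Z$ and $\cC$, such that for all $x,y\in\cD$ with $V(x)\hat V(y)>0$,
\[
\PP(x+S_n=y,\ \tau_x>n)\sim\varkappa\,V(x)\hat V(y)\,a_n^{-d}\,n^{-(p+\hat p)/\alpha}\,\ell(n)\hat\ell(n).
\]
\end{theorem}

Condition \eqref{eq:M} is often automatic, and it is close to necessary:

\begin{proposition}\label{prop:M}
Assume \eqref{eq:A}.
\begin{itemize}
\item[(i)] If $\nu(\cC)>0$, then $p<\alpha$.
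\item[(ii)] If $\PP(\tau_x>n)\le n^{-p/\alpha+o(1)}$ for some $x\in\cC$, then $\EE[|X|^q;\,\delta(X)\ge\eps|X|]<\infty$ for all $0<q<p$ and $\eps>0$.
\end{itemize}
\end{proposition}

Thus, if $\nu$ charges $\cC$, Theorem \ref{thm:main} holds on the \emph{whole} domain of attraction. The same is true in the Gaussian case when $p<2$.

Two borderline situations with $p\ge\alpha$ are not treated here. The first is the endpoint $q=p$ in \eqref{eq:M}, at which (1) is known for walks with finite variance and $p>2$. The second is the case in which $\supp\nu$ meets $\partial\cC\setminus\{0\}$, as for independent heavy-tailed coordinates in the orthant.

\subsection{Difficulties and strategy of proof}

Two tools of the earlier works are missing.

\subsubsection*{No rate of convergence}
In \cite{DW15,DW24,CDPW24}, the function $V$ is obtained by correcting the harmonic function of the limit process. This requires the errors to be summable over all scales. Under \eqref{eq:A} they merely tend to zero, and their accumulated effect is contained in $\ell$.

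\subsubsection*{No Harnack inequality}
If $\nu$ is singular, the Harnack inequality may fail already for $Z$; see \cite{BS07}. The recent boundary Harnack principle of \cite{GR26} allows general kernels, but it concerns $C^1$ domains.

\subsubsection*{Strategy}
We follow an idea that Ros-Oton and Weidner \cite[Section 4]{RW23} introduced to classify blow-ups in obstacle problems with singular kernels. They consider only \emph{monotone} solutions. For these, a lower bound controls the growth at infinity, and this control absorbs the nonlocal tail in the upper bound. A boundary Harnack principle follows, even though the Harnack inequality fails.

For a random walk, the survival probabilities $x\mapsto\PP(\tau_x>n)$ are monotone supersolutions. We control the growth of all such functions in Lemma \ref{lem:growth}, and absorb the tail in Proposition \ref{prop:tight}. The outcome is a boundary Harnack principle with asymptotic constant one, Theorem \ref{thm:BHP}. It is uniform over all monotone supersolutions, so the ratios of survival probabilities form a Cauchy sequence, and no errors have to be summed. Finally, Proposition \ref{prop:mono} shows that on the lattice \emph{every} harmonic function is monotone.

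\subsection{Acknowledgment of earlier ideas}

Besides \cite{RW23}, we draw on the following. The pair of inequalities in Proposition \ref{prop:step} is of the type used for quasi-stationary distributions in \cite{CV23}. Proposition \ref{prop:tight} plays the role of Lawler's separation lemma \cite{Law96}. Rescaled semigroups of Ornstein--Uhlenbeck type were used for the fractional Laplacian in cones in \cite{BKLP24}. The proof of Proposition \ref{prop:mono} adapts the argument of Choquet and Deny \cite{CD60}; translations of harmonic functions of walks in semigroups were studied in \cite{Ign21}. The time reversal in the proof of Theorem \ref{thm:local} is as in \cite{DW15}.

\subsection{Outline}

Section \ref{sec:prelim} contains basic facts on the walk and its limit, and the proof of Proposition \ref{prop:M}. In Section \ref{sec:growth} we prove the growth control, and in Section \ref{sec:limit} we identify the conditional limit. Section \ref{sec:BHP} contains the boundary Harnack principle and the proof of Theorem \ref{thm:main}. Theorems \ref{thm:unique} and \ref{thm:local} are proved in Section \ref{sec:lattice}.

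\section{Preliminaries}\label{sec:prelim}

In this section we collect the estimates that involve a single scale. Assumption \eqref{eq:A} is in force from now on. Constants $c,C>0$ may depend on the walk and on the cone.

We use some standard consequences of \eqref{eq:A}; see \cite[Chapters 15 and 16]{Kal02} and \cite{BGT87}. Each $Z_s$, $s>0$, has a bounded continuous density. The sequence $a_n$ is regularly varying of index $1/\alpha$, and we may take it increasing. The processes $S_{\lfloor n\cdot\rfloor}/a_n$ converge in law to $Z$. Moreover, for all $n\ge1$,
\begin{equation}\label{eq:array}
\PP(|X|>a_n)+a_n^{-2}\,\EE[|X|^2;|X|\le a_n]+a_n^{-1}\big|\EE[X;|X|\le a_n]\big|\le C/n .
\end{equation}

The function $\delta$ is monotone and $(1+L)$-Lipschitz, and $\delta(x+te)=\delta(x)+t$. Every $x$ satisfies $x\preceq(1+L)|x|e$. We call a function \emph{superharmonic} if it satisfies \eqref{eq:harm} with $\ge$ in place of $=$. The functions
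\[
Q_n(x)=\PP(\tau_x>n),\qquad n\ge0,
\]
are monotone, and they are superharmonic because $Q_{n+1}\le Q_n$.

\subsection{The killed limit process}

\begin{lemma}\label{lem:support}
Let $U$ be open and connected, let $y\in U$, let $B\subset U$ be open and nonempty, and let $s>0$. With positive probability, $y+Z$ stays in $U$ on $[0,s]$ and $y+Z_s\in B$.
\end{lemma}

\begin{proof}
Since $Z_1$ has full support, there are $N,c>0$ such that
\[
\PP\big(\sup\nolimits_{u\le1}|Z_u|\le N,\ |Z_1-z|<1\big)\ge c\qquad\forall\,|z|\le2 .
\]
Let $k\in\N$ and $\rho=(s/k)^{1/\alpha}$, and let $y=y_0,\dots,y_k$ satisfy $|y_{i+1}-y_i|\le\rho$. By scaling and the Markov property, the following has positive probability: for each $i$, the process $y+Z$ is within $\rho$ of $y_i$ at time $is/k$, and stays within $(N+1)\rho$ of $y_i$ until time $(i+1)s/k$.

The choice $y_i=y$ shows that the process can wait in any ball around its starting point for any given time. If $\alpha>1$, then $k\rho\to\infty$ as $k\to\infty$. We may then place the $y_i$ on a polygonal path in $U$ from $y$ to $B$, which proves the lemma.

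Let $\alpha\le1$. Then $\nu$ is not carried by a half-space $\{\xi\cdot z\ge0\}$, $\xi\neq0$. Otherwise the strictly stable process $\xi\cdot Z$ would be nonnegative (if $\alpha<1$) or deterministic (if $\alpha=1$). Hence $\supp\nu$ generates $\R^d$ as a convex cone. Since $\supp\nu$ is invariant under dilations, $y$ can be joined to $B$ by a finite chain of points of $U$ with increments in $\supp\nu\setminus\{0\}$.

Split off from $Z$ the compound Poisson process of jumps larger than half of the smallest increment. During a short initial time, with positive probability this process makes approximately the jumps of the chain, while the independent remainder stays small. After that, $y+Z$ can wait in $B$.
\end{proof}

For $y\in\overline\cC$ we set $P_s(y,\cdot)=\PP(y+Z_s\in\cdot\,,\ \sigma_y>s)$. This measure vanishes if $y\in\partial\cC$.

\begin{lemma}\label{lem:conv}
Let $m\to\infty$, $k/m\to s>0$, and $\cC\ni y_m\to y\in\overline\cC$. Then
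\begin{equation}\label{eq:conv}
\PP\big(y_m+S_k/a_m\in\cdot\,,\ \tau_{a_my_m}>k\big)\to P_s(y,\cdot)\qquad\text{weakly},
\end{equation}
and the same holds for the laws of the paths. The map $(s,y)\mapsto P_s(y,\cdot)$ is weakly continuous on $(0,\infty)\times\overline\cC$.
\end{lemma}

\begin{proof}
Let $\Phi_s(y)=\inf_{u\le s}\delta(y+Z_u)$. This functional of the path is a.s.\ continuous, and
\[
\{\Phi_s(y)>0\}\subset\{\sigma_y>s\}\subset\{\Phi_s(y)\ge0\}.
\]
So for the convergence it suffices to show that $\PP(\Phi_s(y)=0)=0$.

The probability $\PP(Z_u\in-\Gamma)$ is positive and independent of $u$. By the zero-one law, $Z$ enters $-\Gamma$ immediately. Hence $\Phi_s(y)<0$ a.s.\ if $y\in\partial\cC$.

Now let $y\in\cC$ and $0<\eps<s$. Since $\Phi_{s-\eps}(z+te)=\Phi_{s-\eps}(z)+t$, we have $\PP(\Phi_{s-\eps}(z)=0)=0$ for all but countably many $z$ on each line parallel to $e$, and so for a.e.\ $z$. As $Z_\eps$ has a density, the Markov property gives $\PP(\Phi_s(y)=0)\le\PP(\Phi_\eps(y)\le0)$. This tends to zero as $\eps\to0$.

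The continuity statement follows from \eqref{eq:conv} by a diagonal argument.
\end{proof}

Lemmas \ref{lem:support} and \ref{lem:conv} will be used together in the following way. Both sides of \eqref{eq:conv} give mass at least $c>0$ to any fixed nonempty open subset of $\cC$, uniformly for $(s,y)$ in a compact subset of $(0,\infty)\times\cC$ and for $m$ large. This also applies with $\Gamma$ in place of $\cC$.

\subsection{Rescaled kernels}

For $t>1$ and integers $1\le m<n$ we define
\begin{align*}
T_tf(y)&=\EE\big[f\big(t^{-1/\alpha}(y+Z_{t-1})\big);\ \sigma_y>t-1\big],\\
T^{m,n}f(y)&=\EE\big[f\big((a_my+S_{n-m})/a_n\big);\ \tau_{a_my}>n-m\big].
\end{align*}
Then $T_tT_{t'}=T_{tt'}$ and $T^{l,m}T^{m,n}=T^{l,n}$. All these kernels preserve the class of nonnegative monotone functions on $\cC$. By Lemma \ref{lem:conv}, $T^{m,n}(y_m,\cdot)\to T_t(y,\cdot)$ weakly if $m\to\infty$, $n/m\to t$, and $y_m\to y$. We set
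\[
A=e+\Gamma,\qquad g(t)=T_t\one_A(e)>0 .
\]
Since $\one_A$ is monotone, $T_t\one_A\ge g(t)$ on $\overline A$. Therefore
\begin{equation}\label{eq:super}
g(tt')\ge g(t)g(t').
\end{equation}
As $\PP(\sigma_e>t-1)\ge g(t)$, this shows that $p<\infty$.

\begin{proof}[Proof of Proposition \ref{prop:M}]
(i) Choose a ball $B$ with $\nu(B)>0$ whose concentric double $B'$ has closure in $\cC$. Given $R>1$, let $\zeta$ be the minimum of $R$ and the exit time of $e+Z$ from $\cC\cap B_R$.

The expected number of jumps with values in $t^{1/\alpha}B$ during $(0,\zeta]$ is $t^{-1}\nu(B)\,\EE\zeta$. For large $t$, such a jump lands in $t^{1/\alpha}B'$, outside $B_R$, so there is at most one. After it, the process stays in $\cC$ and lies in $t^{1/\alpha}A$ at time $t-1$ with probability at least $c$. By scaling, $c$ is independent of $R$. Letting $t\to\infty$ and then $R\to\infty$, we get
\[
\liminf_{t\to\infty}\,t\,g(t)\ge c\,\EE\sigma_e>0 .
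\]
Since $\PP(\sigma_e>t-1)\ge g(t)$, this forces $\EE\sigma_e=\infty$. Hence $g(t)>1/t$ for some $t$, and \eqref{eq:super} gives $p<\alpha$.

(ii) If $\delta(y)\ge a_n$, then $y-a_ne+\Gamma\subset\cC$. So for large $n$,
\[
Q_n(y)\ge\PP(a_ne+S_k\in\Gamma\ \ \forall k\le n)\ge c .
\]
Thus $\PP(\delta(x+X)\ge a_n)\le CQ_{n+1}(x)\le a_n^{-p+o(1)}$, and the claim follows.
\end{proof}

\subsection{A moment bound}

From now on we also assume \eqref{eq:M}. If $p<\alpha$ we fix $q\in(p,\alpha)$. Otherwise we take $q>p\ge\alpha$ from \eqref{eq:M}. We write $w_r(y)=(1+|y|^2)^{r/2}$.

\begin{lemma}\label{lem:moment}
For all $n\ge1$ and $y\in\cC$,
\[
\EE\big[w_q\big((y+X)/a_n\big);\ y+X\in\cC\big]\le(1+C/n)\,w_q(y/a_n).
\]
\end{lemma}

\begin{proof}
Let $\psi(y)=(a_n^2+|y|^2)^{q/2}$ and $\rho=\psi(y)^{1/q}$. Choose $N\ge n$ with $a_N\le\rho<a_{N+1}$. For $|z|\le\rho$ we have
\[
\psi(y+z)\le\psi(y)+\nabla\psi(y)\cdot z+C\rho^{q-2}|z|^2 .
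\]
This is Taylor's formula if $|z|\le\rho/2$, and otherwise all terms are $O(\rho^q)$. By \eqref{eq:array},
\[
\EE[\psi(y+X);\ y+X\in\cC]\le\psi(y)+C\rho^q/N+C\,\EE\big[|X|^q;\ |X|>a_N,\ y+X\in\cC\big].
\]
It remains to bound the last expectation by $C\rho^q/N$.

If $q<\alpha$, then by \eqref{eq:array} and Potter's bounds it is at most
\[
C\sum_{j\ge0}a_{2^{j+1}N}^q\,(2^jN)^{-1}\le Ca_N^q/N .
\]
If $q>\alpha$, note that $y+X\in\cC$ implies $\dist(X,\cC)\le\rho$. So either $|X|\le\rho/\eps$ or $\dist(X,\cC)\le\eps|X|$. By \eqref{eq:M}, the expectation is then at most $C\rho^q/N+C$. Finally, $N\le Ca_N^q$ because $q>\alpha$.
\end{proof}

We iterate the lemma at most $n$ times and apply H\"older's inequality. For $0<r<q$ this gives
\begin{equation}\label{eq:moment}
T^{m,n}w_r(y)\le C_0\,w_r(a_my/a_n)\,\big(T^{m,n}1(y)\big)^{1-r/q},
\end{equation}
with $C_0$ independent of $m$, $n$, and $y$. By Lemma \ref{lem:conv} and lower semicontinuity, the same holds for $T_t$, with $t^{-1/\alpha}$ in place of $a_m/a_n$.

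\section{Growth control}\label{sec:growth}

We now prove the estimates that are uniform over all scales. We fix exponents
\[
p<r_0<r_1<r<q,
\]
and write $w=w_r$. Given integers $\Lambda\ge2$ and $m_0\ge1$, we call a pair $(m,n)$ \emph{admissible} if $m=\lfloor n/\Lambda\rfloor\ge m_0$.

\subsection{From one scale to the next}

The following proposition says that the mass near the boundary or far away decays faster than the mass in the interior.

\begin{proposition}\label{prop:step}
There are $\Lambda$, $m_0$, a compact set $K\subset\cC$, and $b>0$ such that the following holds with $\theta=\Lambda^{-r_0/\alpha}$. If $T=T_\Lambda$, or $T=T^{m,n}$ with $(m,n)$ admissible, then
\begin{gather}
T\one_A\ge\theta\quad\text{on }\overline A,\label{eq:lower}\\
Tw\le\tfrac\theta2\,w+b\one_K\quad\text{and}\quad\one_K\le b\,T\one_A\quad\text{on }\cC.\label{eq:upper}
\end{gather}
\end{proposition}

\begin{proof}
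\textbf{Step 1:} We show that \eqref{eq:upper} holds for every large $\Lambda$, with $m_0,K,b$ depending on $\Lambda$. Take $m_0$ so large that $a_m/a_n\le2\Lambda^{-1/\alpha}$ for admissible pairs.

If $|y|\ge\Lambda^{1/\alpha}$, then \eqref{eq:moment} gives $Tw(y)\le5^{r/2}C_0\Lambda^{-r/\alpha}w(y)$. For large $\Lambda$ this is at most $\frac\theta2w(y)$, since $r>r_0$.

If $|y|\le\Lambda^{1/\alpha}$, then $Tw(y)\le C(T1(y))^{1-r/q}$. By Lemma \ref{lem:conv} and compactness, there are $\eps>0$ and $m_0$ such that this is at most $\theta/2$ whenever $\delta(y)\le\eps$.

The remaining points form the compact set $K=\{|y|\le\Lambda^{1/\alpha},\ \delta(y)\ge\eps\}$. On $K$ we have $Tw\le C$ and, after enlarging $m_0$, also $T\one_A\ge c$. This proves \eqref{eq:upper}.

\textbf{Step 2:} We claim that $g(t)>t^{-r_0/\alpha}$ for some integer $t\ge2$. Suppose not, and let $T=T_\Lambda$ with $\Lambda$ as in Step 1. By \eqref{eq:upper},
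\[
T^{k+1}w(e)\le\tfrac\theta2\,T^kw(e)+b^2g(\Lambda^{k+1})\le\tfrac\theta2\,T^kw(e)+b^2\theta^{k+1}.
\]
Hence $\PP(\sigma_e>\Lambda^k-1)\le T^kw(e)\le C\theta^k$ for all $k$. By \eqref{eq:p} this means $p\ge r_0$, a contradiction.

\textbf{Step 3:} Let $\Lambda$ be a large power of the integer found in Step 2. Then Step 1 applies, and $g(\Lambda)>\theta$ by \eqref{eq:super}. As $A$ is open, Lemma \ref{lem:conv} gives $T^{m,n}\one_A(e)\ge\theta$ for admissible pairs, once $m_0$ is large. Now \eqref{eq:lower} follows by monotonicity.
\end{proof}

We enlarge $m_0$ once more, so that $T^{m,n}\one_A(e)>0$ for $m\ge m_0$ and $2m\le n\le4m$. By monotonicity and iteration,
\begin{equation}\label{eq:positive}
T^{m,n}\one_A>0\quad\text{on }\overline A\qquad\forall\,m\ge m_0,\ n\ge2m .
\end{equation}

\subsection{Monotone supersolutions}

Let $\cF$ be the set of monotone superharmonic Borel functions $F:\cC\to[0,\infty)$ that are not identically zero.

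\begin{lemma}\label{lem:growth}
For all $F\in\cF$, $m\ge m_0$, and $z\in\cC$,
\begin{equation}\label{eq:growth}
F(a_mz)\le C\,w_{r_1}(z)\,F(a_me).
\end{equation}
In particular $F(a_me)>0$. Moreover, $\PP(\sigma_z>s)\le Cw_{r_1}(z)\,\PP(\sigma_e>s)$ for all $s>0$.
\end{lemma}

\begin{proof}
By superharmonicity, monotonicity, and \eqref{eq:lower},
\[
F(a_me)\ge T^{m,\Lambda m}\big[F(a_{\Lambda m}\,\cdot)\big](e)\ge\theta\,F(a_{\Lambda m}e).
\]
Hence $F(a_{\Lambda^km}e)\le\Lambda^{kr_0/\alpha}F(a_me)$ for all $k\ge0$. Let $k$ be minimal with $a_{\Lambda^km}\ge(1+L)|z|a_m$. Then $a_mz\preceq a_{\Lambda^km}e$. Since $r_1>r_0$, Potter's bounds give $\Lambda^{kr_0/\alpha}\le Cw_{r_1}(z)$. This proves \eqref{eq:growth}.

The function $u(z)=\PP(\sigma_z>s)$ is monotone. By scaling and \eqref{eq:lower}, for every $R>0$,
\[
u(Re)\ge\PP\big(\sigma_{Re}>s+R^\alpha(\Lambda-1)\big)\ge\theta\,u(\Lambda^{1/\alpha}Re).
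\]
So the same iteration applies to $u$.
\end{proof}

\subsection{Absorbing the tail}

For $x\in\cC$ we define
\[
W_n(x)=\EE\big[w\big((x+S_n)/a_n\big);\ \tau_x>n\big],\qquad I_n(x)=\PP\big(x+S_n\in a_nA,\ \tau_x>n\big).
\]
Then $I_n\le Q_n\le W_n$, and $W_n$ is finite by Lemma \ref{lem:moment}. Let
\[
\cC_+=\{x\in\cC:\ I_n(x)>0\text{ for some }n\ge m_0\}.
\]
The function $I_{m_0}$ is monotone, and $I_{m_0}(Re)\to1$ as $R\to\infty$. So we can fix a point $x_0\in\cC_+\cap\Z^d$ with $x_0\succeq a_{m_0}e$.

\begin{proposition}\label{prop:tight}
If $x\in\cC_+$, there is $B=B(x)$ such that $0<W_n(x)\le B\,I_n(x)$ for all large $n$. If $x\in\cC\setminus\cC_+$, then $W_n(x)/I_n(x_0)\to0$.
\end{proposition}

\begin{proof}
By the Markov property and Proposition \ref{prop:step}, for admissible $(m,n)$,
\[
W_n\le\tfrac\theta2\,W_m+b^2I_n,\qquad I_n\ge\theta\,I_m .
\]
If $x\in\cC_+$, then $I_n(x)>0$ for all large $n$, by \eqref{eq:positive}. Hence, for large $n$,
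\[
\frac{W_n(x)}{I_n(x)}\le\frac12\,\frac{W_m(x)}{I_m(x)}+b^2,
\]
and the quotient is bounded. If $x\notin\cC_+$, then $I_n(x)=0$ for $n\ge m_0$. So $W_n(x)/I_n(x_0)\le\frac12W_m(x)/I_m(x_0)$ for large $n$, and this quotient tends to zero.
\end{proof}

\section{The conditional limit}\label{sec:limit}

For $x\in\cC_+$, let $\mu_n^x$ be the law of $(x+S_n)/a_n$ conditioned on $\tau_x>n$. By Proposition \ref{prop:tight},
\begin{equation}\label{eq:tight}
\mu_n^x(w)\le B\quad\text{and}\quad\mu_n^x(A)\ge1/B\qquad\text{for all large }n .
\end{equation}
This section is devoted to the following result.

\begin{proposition}\label{prop:limit}
There is an absolutely continuous probability measure $\pi$ on $\cC$, with full support and depending only on $Z$ and $\cC$, such that $\mu_n^x\to\pi$ weakly for all $x\in\cC_+$. Moreover, $Q_n(x)$ is regularly varying in $n$ with index $-p/\alpha$.
\end{proposition}

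We first prove its counterpart for the limit process.

\begin{lemma}\label{lem:stable}
There are a positive monotone function $M\le Cw$ on $\cC$, an absolutely continuous probability measure $\pi$ with full support in $\cC$, and $\eta>0$, such that for all $t>1$ and all Borel $f$ with $|f|\le1$,
\begin{equation}\label{eq:stable}
\pi(T_tf)=t^{-p/\alpha}\pi(f),\qquad\big|t^{p/\alpha}T_tf-\pi(f)M\big|\le Ct^{-\eta}w .
\end{equation}
\end{lemma}

In particular $\PP(\sigma_y>t)\sim M(y)t^{-p/\alpha}$, and $\pi$ is the Yaglom limit of $Z$ in $\cC$.

The proof uses Harris' theorem in the following form; see \cite[Theorem 1.2]{HM11}. Let $P$ be a Markov kernel and let $U\ge0$ be a finite function with $PU\le\frac12U+C$. Assume that, for each $R$, the measures $P(y,\cdot)$ with $U(y)\le R$ dominate a common nonzero measure. Then $P$ has an invariant probability measure $\pi_*$ with $\pi_*(U)<\infty$, and there is $\rho<1$ such that
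\[
|P^k\varphi-\pi_*(\varphi)|\le C\rho^k(1+U)\qquad\text{whenever }|\varphi|\le1+U .
\]

\begin{proof}[Proof of Lemma \ref{lem:stable}]
We write $T=T_\Lambda$ and $v_k=T^k1(e)$.

\textbf{Step 1:} We construct an eigenfunction. The recursion in the proof of Proposition \ref{prop:tight} gives $T^kw(e)\le CT^k\one_A(e)$ for $k\ge1$. By monotonicity and Lemma \ref{lem:growth},
\[
v_l\one_A\le T^l1\le Cv_lw_{r_1}.
\]
Applying $T^k$ at the point $e$, we get $cv_kv_l\le v_{k+l}\le Cv_kv_l$. Hence $c\lambda^k\le v_k\le C\lambda^k$ for some $\lambda$, and $\lambda\ge\theta$ by \eqref{eq:lower}. Comparing with \eqref{eq:p}, we find $\lambda=\Lambda^{-p/\alpha}$.

The functions $M_N=\frac1N\sum_{k=1}^N\lambda^{-k}T^k1$ are monotone, and they satisfy
\[
c\one_{\overline A}\le M_N\le Cw_{r_1},\qquad|TM_N-\lambda M_N|\le Cw_{r_1}/N .
\]
Along a subsequence, $M_N/w_{r_1}$ converges weakly-$*$ in $L^\infty(\cC)$. Each measure $T(y,\cdot)$ has a density and integrates $w_{r_1}$. So $TM_N$ converges at every point along this subsequence, and therefore so does $M_N$. The limit $M$ is monotone and satisfies $c\one_{\overline A}\le M\le Cw_{r_1}$. By dominated convergence, $TM=\lambda M$.

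Since $M\ge cT\one_A$, the function $M$ is bounded below on compact subsets of $\cC$. Since $M\le CTw_{r_1}$, Lemma \ref{lem:conv} and \eqref{eq:moment} show that $M\to0$ at $\partial\cC$, uniformly on bounded sets.

\textbf{Step 2:} We apply Harris' theorem to
\[
Pf=\frac{T(Mf)}{\lambda M},\qquad U=\frac wM .
\]
By \eqref{eq:upper} and $\lambda\ge\theta$, we have $PU\le\frac12U+C$. By Step 1 and $r>r_1$, each sublevel set of $U$ lies in a compact set $K'\subset\cC$. So it suffices to show that the measures $P_{\Lambda-1}(y,\cdot)$, $y\in K'$, dominate a multiple of Lebesgue measure on a fixed ball compactly contained in $\cC$.

Let $s=(\Lambda-1)/3$, and choose $\rho_0>0$ with $B_{4\rho_0}(e)\subset\cC$. The measure
\[
\omega=\PP\big(Z_s\in\cdot\,,\ \sup\nolimits_{u\le s}|Z_u|<\rho_0\big)
\]
is nonzero and absolutely continuous. Hence the density of $\omega*\omega$ dominates a nonzero nonnegative continuous function. It is therefore bounded below on some ball $B_{2\eps}(z_0)$ with $|z_0|\le2\rho_0$ and $\eps\le\rho_0$. We also have $P_s(y,B_\eps(e))\ge c$ for $y\in K'$. By the Markov property, $P_{3s}(y,\cdot)$ dominates a multiple of Lebesgue measure on $B_\eps(e+z_0)$, as required.

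Set $\pi(f)=\pi_*(f/M)$, and multiply $M$ by a constant so that $\pi(1)=1$. Harris' theorem with $\varphi=f/M$ gives
\begin{equation}\label{eq:harris}
\big|\lambda^{-k}T^kf-\pi(f)M\big|\le C\rho^kw\qquad\text{for }|f|\le1 .
\end{equation}

\textbf{Step 3:} We pass to general $t$. Since $T_t$ commutes with $T$, \eqref{eq:harris} yields $\pi(T_tf)M=\pi(f)T_tM$. Taking $f=1$, we deduce
\[
T_tM=\lambda(t)M,\qquad\pi(T_tf)=\lambda(t)\pi(f),\qquad\text{where }\lambda(t)=\pi(T_t1).
\]
The function $\lambda(t)$ is positive, nonincreasing, and multiplicative, and $\lambda(\Lambda)=\Lambda^{-p/\alpha}$. So $\lambda(t)=t^{-p/\alpha}$.

For $t=\Lambda^ks$ with $s\in(1,\Lambda]$, we apply \eqref{eq:harris} to $T_sf$ and obtain \eqref{eq:stable}. Finally, $\pi=\lambda^{-1}\pi T$ is absolutely continuous, and it has full support by Lemma \ref{lem:support}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
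By \eqref{eq:tight}, the measures $\mu_n=\mu_n^x$ are tight. Let $\mu$ be their limit along some subsequence. Fix a large $t$ and put $m=\lfloor n/t\rfloor$. Along a further subsequence, $\mu_m$ converges to a probability measure $\tilde\mu$ on $\overline\cC$. For continuous $f$ with $|f|\le1$, Lemma \ref{lem:conv} gives
\[
\mu(f)=\lim\frac{\mu_m(T^{m,n}f)}{\mu_m(T^{m,n}1)}=\frac{\tilde\mu(T_tf)}{\tilde\mu(T_t1)} .
\]
Set $M=0$ on $\partial\cC$. By \eqref{eq:tight} we have $\tilde\mu(w)\le B$ and $\tilde\mu(M)\ge M(e)\tilde\mu(\overline A)\ge M(e)/B$. So \eqref{eq:stable} yields $\mu(f)=\pi(f)+O(t^{-\eta})$. As $t$ is arbitrary, $\mu=\pi$.

Finally, if $m\to\infty$ and $n/m\to t>1$, then
\[
\frac{Q_n(x)}{Q_m(x)}=\mu_m(T^{m,n}1)\to\pi(T_t1)=t^{-p/\alpha}.\qedhere
\]
\end{proof}

\section{A boundary Harnack principle for monotone functions}\label{sec:BHP}

For $F\in\cF$ we write $F_n(x)=\EE[F(x+S_n);\,\tau_x>n]$. Note that $F_n(x_0)\ge I_n(x_0)F(a_ne)>0$ for large $n$. The next theorem is the central result of the paper.

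\begin{theorem}\label{thm:BHP}
There is a function $V:\cC\to[0,\infty)$, positive exactly on $\cC_+$, such that for every $x\in\cC$,
\[
\lim_{n\to\infty}\ \sup_{F\in\cF}\left|\frac{F_n(x)}{F_n(x_0)}-V(x)\right|=0 .
\]
\end{theorem}

In its proof, a version of Helly's selection theorem takes the place of regularity estimates.

\begin{lemma}\label{lem:helly}
Let $G_n$ be monotone functions on $\cC$ that are locally uniformly bounded. Then there are a subsequence and a Borel function $G$ with the following property. For a.e.\ $z\in\cC$, we have $G_n(z_n)\to G(z)$ whenever $z_n\to z$.
\end{lemma}

\begin{proof}
Let $E\subset\cC$ be countable and dense. Along a subsequence, $G_n$ converges on $E$ to some $G_\infty$. Define
\begin{align*}
G^+(z)&=\inf\{G_\infty(y):y\in E,\ y-z\in\Gamma\},\\
G^-(z)&=\sup\{G_\infty(y):y\in E,\ z-y\in\Gamma\}.
\end{align*}
These functions are semicontinuous. If $z_n\to z$, then
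\[
G^-(z)\le\liminf G_n(z_n)\le\limsup G_n(z_n)\le G^+(z).
\]
Moreover, $G^+(z)\le G^-(z+te)$ for $t>0$. So on each line parallel to $e$, the intervals $(G^-(z),G^+(z))$ are disjoint, and only countably many of them are nonempty. Hence $G^-=G^+$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BHP}]
Let $x\notin\cC_+$. Lemma \ref{lem:growth} gives $F_n(x)\le CW_n(x)F(a_ne)$. Hence $F_n(x)/F_n(x_0)\le CW_n(x)/I_n(x_0)$, which tends to zero by Proposition \ref{prop:tight}. We set $V(x)=0$.

Now let $x\in\cC_+$. We claim that
\begin{equation}\label{eq:claim}
\frac{F_n(x)}{F_n(x_0)}=\big(1+o(1)\big)\frac{Q_n(x)}{Q_n(x_0)}\qquad\text{uniformly in }F\in\cF .
\end{equation}
If this fails, it fails along some subsequence for functions $F^{(n)}\in\cF$. Put
\[
G_n(z)=\frac{F^{(n)}(a_nz)}{F^{(n)}(a_ne)} .
\]
Then $G_n$ is monotone, and $\one_A\le G_n\le Cw_{r_1}$ by Lemma \ref{lem:growth}. Pass to a subsequence as in Lemma \ref{lem:helly}.

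By Proposition \ref{prop:limit} and Skorokhod's representation, there are random variables $Y_n\to Y$ a.s., with laws $\mu_n^x$ and $\pi$. Since $\pi$ is absolutely continuous, $G_n(Y_n)\to G(Y)$ a.s. The variables $G_n(Y_n)$ are uniformly integrable, by \eqref{eq:tight} and $r_1<r$. Therefore
\[
\mu_n^x(G_n)\to\pi(G)\ge\pi(A)>0,
\]
and the same holds for $x_0$. So $\mu_n^x(G_n)/\mu_n^{x_0}(G_n)\to1$. This is \eqref{eq:claim} for the functions $F^{(n)}$, a contradiction.

We apply \eqref{eq:claim} to $F=Q_k\in\cF$, for which $F_n=Q_{n+k}$. This gives
\[
\frac{Q_{n+k}(x)}{Q_{n+k}(x_0)}=\big(1+o(1)\big)\frac{Q_n(x)}{Q_n(x_0)}\qquad\text{uniformly in }k\ge0 .
\]
Hence $\log\big(Q_n(x)/Q_n(x_0)\big)$ is a Cauchy sequence, and $Q_n(x)/Q_n(x_0)$ converges to some $V(x)\in(0,\infty)$. Together with \eqref{eq:claim}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
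\textbf{Step 1:} We prove (i) and the properties of $V$. Let $\ell(n)=n^{p/\alpha}Q_n(x_0)$, which is slowly varying by Proposition \ref{prop:limit}. Theorem \ref{thm:BHP} with $F=1$ gives $Q_n/Q_n(x_0)\to V$ pointwise. This proves (i), and shows that $V$ is Borel and monotone. Next,
\[
\frac{Q_{n+1}(x)}{Q_n(x_0)}=\EE\left[\frac{Q_n(x+X)}{Q_n(x_0)};\ x+X\in\cC\right].
\]
The left side tends to $V(x)$. By Lemma \ref{lem:growth} and $x_0\succeq a_{m_0}e$, the integrand is at most $Cw_{r_1}(x+X)$. This is integrable on $\{x+X\in\cC\}$ by Lemma \ref{lem:moment}. So $V$ is harmonic, by dominated convergence.

Choose $k$ and $R$ such that $\PP(S_k\in A,\ \max_{j\le k}|S_j|\le R)>0$, and let $\delta(x)>(1+L)R$. By repeating this event $j$ times, the walk reaches $x+je+\Gamma$ without leaving $\cC$. For large $j$ we have $V\ge V(x_0)=1$ on this set. Hence $V(x)>0$.

\textbf{Step 2:} We prove (ii). Let $x\in\cC_+$ and $Y^n_t=(x+S_{\lfloor nt\rfloor})/a_n$. Fix $\eps\in(0,\frac12)$, and apply the Markov property at time $\lfloor\eps n\rfloor$. By Proposition \ref{prop:limit} and Lemma \ref{lem:conv}, the conditional law of $Y^n\one_{[\eps,1]}$ converges. On $[\eps,1]$, the limit is the stable process started from the dilation of $\pi$ by $\eps^{1/\alpha}$ and conditioned to stay in $\cC$.

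It suffices to show that, for every $\rho>0$,
\begin{equation}\label{eq:small}
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \PP\Big(\max_{k\le\eps n}|x+S_k|>\rho a_n\ \Big|\ \tau_x>n\Big)=0 .
\end{equation}
Indeed, the conditional laws of $Y^n$ then form a Cauchy sequence in the Prokhorov metric, and the limit is determined by the laws just described.

By Lemma \ref{lem:moment} and Jensen's inequality, for each $j\ge1$ and $y\in\cC$ the sequence
\[
(1+C/j)^{-k}\,w\big((y+S_k)/a_j\big)\one_{\{\tau_y>k\}},\qquad k\ge0,
\]
is a supermartingale. We use the maximal inequality and the Markov property at time $j$. Since $W_j(x)\le CQ_j(x)$ for all $j$, with $C$ depending on $x$, we get
\[
\PP\Big(\max_{j\le k\le2j}|x+S_k|>\rho a_n,\ \tau_x>2j\Big)\le C\,W_j(x)\Big(\frac{a_j}{\rho a_n}\Big)^r\le C\,\frac{Q_j(x)a_j^r}{\rho^ra_n^r}.
\]
The sequence $Q_j(x)a_j^r$ is regularly varying with index $(r-p)/\alpha>0$. We sum over the powers of two $j\le\eps n$ and divide by $Q_n(x)$. The $\limsup$ in \eqref{eq:small} is then at most $C\rho^{-r}\eps^{(r-p)/\alpha}$, which proves \eqref{eq:small}.
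\end{proof}

\section{Uniqueness and the local limit theorem}\label{sec:lattice}

Theorem \ref{thm:BHP} applies only to monotone functions. We first show that on the lattice this is no restriction, and then prove the two remaining theorems.

\subsection{Harmonic functions are monotone}

The following result does not use \eqref{eq:M}.

\begin{proposition}\label{prop:mono}
Let $X\in\Z^d$, and assume \eqref{eq:A} and \eqref{eq:I}. Then every harmonic function $h:\cD\to[0,\infty)$ is monotone.
\end{proposition}

\begin{proof}
We use two simple facts. First, by \eqref{eq:I} and optional stopping, every superharmonic $f\ge0$ on $\cD$ satisfies
\begin{equation}\label{eq:chain}
f(y)\le C_Rf(x)\qquad\forall\,x,y\in\cD\setminus\cD_0\ \text{ with }|x-y|\le R .
\end{equation}
Second, a superharmonic function that is nonnegative on $\cD\setminus\cD_0$ is nonnegative on $\cD$. This holds because the walk leaves the finite set $\cD_0$ almost surely.

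If $h$ vanishes at a point of $\cD\setminus\cD_0$, these facts give $h\equiv0$. So let $h>0$ on $\cD\setminus\cD_0$. Fix $v\in\overline\Gamma\cap\Z^d$. Since $\cD+v\subset\cD$, the function $h(\cdot+v)$ is superharmonic on $\cD$. Set
\[
\kappa=\inf_{x\in\cD\setminus\cD_0}\frac{h(x+v)}{h(x)},\qquad f=h(\cdot+v)-\kappa h .
\]
Then $f$ is superharmonic, and hence nonnegative on $\cD$. It remains to prove that $\kappa\ge1$.

Choose $x_j\in\cD\setminus\cD_0$ with $f(x_j)/h(x_j)\to0$. Let $\Gamma'=(R_0e+\Gamma)\cap\Z^d$, where $R_0>0$ exceeds the values of $\delta$ on $\cD_0$. Then $x_j+\Gamma'\subset\cD\setminus\cD_0$. By \eqref{eq:chain}, a subsequence of $h(x_j+\cdot)/h(x_j)$ converges on $\Gamma'$ to a positive function $H$. The increments of $\log H$ over bounded distances are uniformly bounded.

Applying \eqref{eq:chain} to $f$, we find $H(z+v)=\kappa H(z)$ on $\Gamma'$. In particular $\kappa>0$. By Fatou's lemma,
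\begin{equation}\label{eq:H}
\sum_{y:\ z+y\in\Gamma'}\PP(X=y)\,\frac{H(z+y)}{H(z)}\le1\qquad\forall z\in\Gamma' .
\end{equation}

Let $E_N\subset\Gamma'$ be a lattice cube of side $N$ at distance at least $N$ from the boundary of $R_0e+\Gamma$. Along a subsequence, the limit
\[
\chi(y)=\lim_{N\to\infty}\frac1{|E_N|}\sum_{z\in E_N}\log\frac{H(z+y)}{H(z)}
\]
exists for all $y\in\Z^d$. The summands are bounded, so translating $E_N$ by a fixed vector changes the average by $O(1/N)$. Hence $\chi$ is additive, that is, $\chi(y)=\xi\cdot y$ for some $\xi\in\R^d$. Moreover, $\xi\cdot v=\log\kappa$.

We keep finitely many terms in \eqref{eq:H}, average over $z\in E_N$, and use Jensen's inequality. In the limit we obtain $\EE\exp(\xi\cdot X)\le1$. Therefore
\[
\PP(\xi\cdot S_n>a_n)\le\exp(-a_n)\to0 .
\]
Since $Z_1$ has full support, this forces $\xi=0$. Thus $\kappa=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

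\begin{proof}
(i) If $h\not\equiv0$, then $h\in\cF$ and $h_n=h$ for all $n$. Theorem \ref{thm:BHP} gives $h=h(x_0)V$.

(ii) Let $h\not\equiv0$. By Proposition \ref{prop:mono}, $h$ is monotone on $\cD$. We extend it to $\cC$ by
\[
F(z)=\inf\{h(y):y\in\cD,\ y\succeq z\}.
\]
This function is Borel, finite, and monotone, and $F=h$ on $\cD$. If $y\in\cD$ and $y\succeq z$, then
\[
\EE[F(z+X);\,z+X\in\cC]\le\EE[h(y+X);\,y+X\in\cC]=h(y).
\]
Taking the infimum over $y$, we see that $F\in\cF$. For $x\in\cD$ we have $F_n(x)=h(x)$, and $x_0\in\cD$. So Theorem \ref{thm:BHP} gives $h=h(x_0)V$ on $\cD$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

We use the local limit theorem for the free walk \cite{Rva62}. Under the hypotheses of Theorem \ref{thm:local}, it states that
\begin{equation}\label{eq:LLT}
\sup_{z\in\Z^d}\big|a_n^d\,\PP(S_n=z)-\mathsf p(z/a_n)\big|\to0,
\end{equation}
where $\mathsf p$ is the density of $Z_1$.

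\begin{proof}
For $z,z'\in\cD$, time reversal gives
\[
k_n(z,z'):=a_n^d\,\PP(z+S_n=z',\ \tau_z>n)=a_n^d\,\PP(z'-S_n=z,\ \hat\tau_{z'}>n).
\]
By \eqref{eq:LLT}, $k_n\le C$. Let $j=\lfloor\eps n\rfloor$ with $\eps<\frac12$. The Markov property at time $j$ yields
\begin{align*}
|k_n(z,z')-k_n(\tilde z,z')|\le{}&C\,\PP(\tau_z\le j)+C\,\PP(\tau_{\tilde z}\le j)\\
&+C\sum_{u\in\Z^d}\big|\PP(z+S_j=u)-\PP(\tilde z+S_j=u)\big| .
\end{align*}
Let $z/a_n$ and $\tilde z/a_n$ stay in a compact subset of $\cC$. Then the first two terms are small if $\eps$ is small and $n$ is large. For fixed $\eps$, the last term tends to zero if $|z-\tilde z|=o(a_n)$, by \eqref{eq:LLT} and Scheff\'e's lemma. By time reversal, the same estimate holds in the second variable.

The rescaled functions $k_n$ are thus bounded and asymptotically equicontinuous on compact subsets of $\cC\times\cC$. By Lemma \ref{lem:conv}, every subsequential limit $k$ is such that $k(z,\cdot)$ is the continuous density of $P_1(z,\cdot)$. Hence $k$ is unique and not identically zero, and
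\[
k_n(z_n,z_n')\to k(z,z')\qquad\text{whenever }\ z_n/a_n\to z\in\cC,\ \ z_n'/a_n\to z'\in\cC .
\]

Now write $n=2l+l'$ with $l=\lfloor n/3\rfloor$. We decompose the path at the times $l$ and $l+l'$, and reverse its last part. This gives
\[
\PP(x+S_n=y,\ \tau_x>n)=a_{l'}^{-d}\,Q_l(x)\hat Q_l(y)\iint k_{l'}(a_lz,a_lz')\,\mu_l^x(dz)\,\hat\mu_l^y(dz').
\]
By Proposition \ref{prop:limit}, applied to both walks, the integral converges to $\iint k\,d\pi\,d\hat\pi$. This limit is positive, because $\pi$ and $\hat\pi$ have full support. Theorem \ref{thm:main}(i) and regular variation now give the result, with
\[
\varkappa=3^{(d+p+\hat p)/\alpha}\iint k\,d\pi\,d\hat\pi .\qedhere
\]
\end{proof}

\end{document}
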